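\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\Fbar}{\overline{\mathbb F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Nm}{N}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
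\newtheorem*{maintheorem}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Class numbers in cyclotomic towers of non-abelian fields]{Class numbers in the cyclotomic $\Z_2$- and $\Z_3$-extensions of non-abelian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Washington proved that, for distinct primes $p$ and $\ell$, the $\ell$-part of the class number is bounded in the cyclotomic $\Z_p$-extension of an abelian number field. For $p=2$ and $p=3$, and for \emph{every} prime $\ell\neq p$, we prove the same for every number field contained in an abelian extension of an imaginary quadratic field. This includes all complex cubic fields and all ray class fields of imaginary quadratic fields.
\end{abstract}

\maketitle

\section{Introduction}
Fix a prime $p$, and write $\B_{p,n}$ for the subfield of degree $p^n$ in the cyclotomic $\Z_p$-extension of $\Q$. For a number field $K$, the fields
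$$K_n=K\B_{p,n}$$
are the layers of the cyclotomic $\Z_p$-extension of $K$. The $p$-part of the class number $h(K_n)$ is described by Iwasawa theory. There is no comparable structure theory for the $\ell$-part when $\ell$ is a prime different from $p$.

For $K=\Q$, Coates \cite{Coates} asked whether all these class numbers equal $1$, the case $p=2$ being Weber's class number problem. Miller \cite{Miller} conjectured that they do, on the strength of the Cohen--Lenstra heuristics. The basic unconditional result treats one prime $\ell$ at a time \cite{Washington78}.

\begin{theorem}[Washington]\label{Washington}
Let $K$ be an abelian extension of $\Q$ of finite degree, and let $\ell\neq p$ be a prime. Then the power of $\ell$ dividing $h(K_n)$ is constant for all large $n$.
\end{theorem}

Sinnott \cite{Sinnott} found a second proof, and Friedman \cite{Friedman} extended the theorem to composita of finitely many cyclotomic towers. For $K=\Q$ one can often show that the constant is $1$, as in the following results \cite{Horie,FK}.

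\begin{theorem}[Horie]
For each $p$, the primes $\ell$ that divide none of the numbers $h(\B_{p,n})$ have density $1$.
\end{theorem}

\begin{theorem}[Fukuda, Komatsu]
No prime $\ell<10^9$ divides any of the numbers $h(\B_{2,n})$.
\end{theorem}

The hypothesis that $K$ is abelian ought to be unnecessary. In the analogous tower of constant field extensions of a function field, the $\ell$-part of the class number is bounded for every curve. This suggests the following statement. The question of how the $\ell$-part grows over a general base field goes back to \cite{Washington75}, where it is also shown that it can be unbounded in a non-cyclotomic $\Z_p$-extension.

\begin{conjecture}\label{General}
For every number field $K$ and all primes $\ell\neq p$, the power of $\ell$ dividing $h(K_n)$ is constant for all large $n$.
\end{conjecture}

This is the counterpart for $\ell\ne p$ of Iwasawa's conjecture that $\mu=0$. A formal argument extends Theorem \ref{Washington} to subfields of Galois $\ell$-extensions of abelian fields, which for a given non-abelian $K$ accounts for at most one prime $\ell$. We know of no other case of Conjecture \ref{General} in the literature. Over imaginary quadratic fields there are analogues of Theorem \ref{Washington} for two \emph{other} towers, under hypotheses on the field and on both primes. Lamplugh \cite{Lamplugh} treats the tower ramified at one split prime, and Kundu and Lei \cite{KunduLei} treat the anticyclotomic tower; see also the non-vanishing theorems of Hida \cite{Hida} and Hsieh \cite{Hsieh}. Like Sinnott's proof, those arguments reduce an $L$-value to a bounded number of values of fixed algebraic functions. No such reduction is known for the cyclotomic tower of a non-abelian field.

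We prove Conjecture \ref{General} for a large class of non-abelian fields, in Weber's tower and in the $\Z_3$-tower.

\begin{maintheorem}
Let $p=2$ or $p=3$, and let $K$ be a number field contained in an abelian extension of an imaginary quadratic field. Then for every prime $\ell\neq p$, the power of $\ell$ dividing $h(K_n)$ is constant for all large $n$.
\end{maintheorem}

There is no condition on the imaginary quadratic field, or on the way $p$ and $\ell$ decompose in it. The prime $\ell$ may be $2$, and it may divide the degree or the discriminant of $K$.

\begin{corollary}
For $p=2$ and $p=3$, Conjecture \ref{General} holds for
\begin{enumerate}
\item every cubic field of negative discriminant;
\item every field $\Q(a^{1/3})$, $\Q(a^{1/4})$ or $\Q(a^{1/6})$ with $a\in\Q$;
\item the Hilbert class field and all ray class fields of every imaginary quadratic field;
\item every division field of an elliptic curve over $\Q$ with complex multiplication.
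\end{enumerate}
\end{corollary}

Indeed, in (1) the Galois closure is cyclic over the quadratic resolvent field, in (2) Kummer theory applies over $\Q(\sqrt{-3})$ or $\Q(i)$, and in (4) the torsion points generate an abelian extension of the field of complex multiplication.

To prove the Main Theorem, we break the class group modulo $\ell$ into pieces indexed by characters of the imaginary quadratic field. Each piece not covered by Theorem \ref{Washington} is embedded in the Tate--Shafarevich group of an abelian variety with complex multiplication. The formula of Birch and Swinnerton-Dyer holds for these varieties at every prime, by a theorem of Burungale and Flach \cite{BF} that rests on the main conjectures of Rubin \cite{Rubin} and of Johnson-Leung and Kings \cite{JLK}. Two things then remain to be shown.

The first is that almost all the twisted $L$-values of a form of weight $2$ are units at $\ell$, when measured against the periods of the form. Kim and Sun \cite{KimSun} approached this question by asking whether modular symbols with denominator $p^n$ generate the homology of the modular curve. The recent preprint \cite[Theorem 4.9]{Cusp} proves such a generation theorem over $\Z_\ell$ for all large $n$, at levels $N$ for which $\ell$ does not divide the order of $(\Z/N)^\times$. We need a closely related statement, for every $\ell\neq p$ and with numerators in one residue class, and we give an elementary proof of it. The second is that the periods of the form can be compared with the N\'eron periods with no loss at any $\ell$. For this we adapt the integrality of the Manin constant, in the form used by Stevens \cite{Stevens}.

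Section 2 contains the statement on modular symbols, and Section 3 applies it to twisted sums. Periods are compared in Section 4. Section 5 shows that almost all the twisted Selmer groups vanish, and Section 6 passes to class groups. Section 7 describes what remains open.

Throughout, $p$ and $\ell$ are distinct primes. We regard $\overline\Q$ as a subfield of $\C$ and fix a valuation ring $\cO$ of $\overline\Q$ above $\ell$. Its residue field is denoted by $\Fbar$, and a tilde denotes reduction. Let $\mathcal X$ be the group of Dirichlet characters belonging to the fields $\B_{p,n}$, $n\geq0$. For $p\le3$ these are exactly the even characters of $p$-power conductor.

\section{Modular symbols with denominator a power of $p$}
In this section $p$ is any prime.

\begin{definition}
A \emph{symbol of level $M$} is a function $\Psi$ from $\mathbb P^1(\Q)$ to a field, such that $\Psi(\infty)=0$ and such that, for each $\gamma\in\Gamma_1(M)$, the difference $\Psi(\gamma x)-\Psi(x)$ is independent of $x$. This difference, which equals $\Psi(\gamma\infty)$, is the \emph{period} of $\gamma$.
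\end{definition}

The period is a homomorphism on $\Gamma_1(M)$. It vanishes on every element with a fixed point in $\mathbb P^1(\Q)$. In particular $\Psi(x+1)=\Psi(x)$.

The following identity relates four denominators. The use of a power of $p$ in a prescribed residue class is modelled on the role of units in Serre's solution of the congruence subgroup problem for $\mathrm{SL}_2$ \cite{Serre}.

\begin{lemma}\label{Exchange}
Let $\Psi$ be a symbol of level $M$, where $p\mid M$. Let $Q=p^mQ_0$ and $t=p^jt_0$ be positive integers with $p\nmid Q_0t_0$, $M\mid t$ and $Q_0\mid t_0$. Let $y$ be prime to $Q$, and let $d\geq1$ be such that
$$w=\frac{1+ty-p^d}{t_0Q_0}$$
is an integer. Put $n=m+j$. Then there are integers $y'$ and $w'$ with
$$y'(1+ty)\equiv y \pmod Q,\qquad w'\equiv w\pmod{p^j},$$
such that
\begin{equation}\label{FourTerm}
\Psi\Big(\frac yQ\Big)-\Psi\Big(\frac{y'}Q\Big)=\Psi\Big(\frac w{p^n}\Big)-\Psi\Big(\frac{w'}{p^{n+d}}\Big).
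\end{equation}
\end{lemma}

\begin{proof}
Put $\alpha=1+ty$. Every prime factor of $Q$ divides $t$, so $\alpha$ is prime to $tQ$. Choose integers $\beta,\delta$ with $\alpha\delta-\beta tQ=1$. Then $\alpha\equiv\delta\equiv1\pmod t$, and
$$\gamma=\begin{pmatrix}\delta&-\beta\\-tQ&\alpha\end{pmatrix}\in\Gamma_1(M).$$
Since $tQw=p^n(\alpha-p^d)$, we have
$$\gamma\binom yQ=\binom{\delta y-\beta Q}{Q},\qquad \gamma\binom w{p^n}=\binom{\delta w-\beta p^n}{p^{n+d}}.$$
Take $y'=\delta y-\beta Q$ and $w'=\delta w-\beta p^n$. The congruences hold, and both sides of \eqref{FourTerm} equal minus the period of $\gamma$.
\end{proof}

\begin{proposition}\label{Rigidity}
Let $s\geq1$, and let $\Psi$ be a symbol of level $M$, where $p^s\mid M$. Suppose that
\begin{equation}\label{Eigen}
\Psi(x+p^{-s})=\kappa\,\Psi(x)\qquad(x\in\Q)
\end{equation}
with a constant $\kappa\neq1$. Suppose also that there are an integer $w_0$ prime to $p$ and an infinite set $\mathcal N$ of positive integers such that
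\begin{equation}\label{Hypothesis}
\Psi(w/p^n)=0\qquad\text{for all } n\in\mathcal N \text{ and all } w\equiv w_0\pmod{p^s}.
\end{equation}
Then all periods of $\Psi$ vanish.
\end{proposition}

\begin{proof}
Write $M=p^eM_0$ with $p\nmid M_0$, so that $e\geq s$. We use the following observation twice.

\medskip
\noindent$(*)$ \emph{Let $Q$ and $t$ be as in Lemma \ref{Exchange}, with $j\leq m-s$. Suppose that for each $y$ prime to $Q$, the exponent $d$ can be chosen so that the right side of \eqref{FourTerm} vanishes. Then $\Psi(y/Q)=0$ for all $y$ prime to $Q$.}
\medskip

To see this, note that $y'^{-1}\equiv y^{-1}+t\pmod Q$. So $\Psi(y/Q)$, as a function of $y^{-1}\in(\Z/Q)^\times$, is invariant under translation by $t$. It therefore depends only on the class of $y$ modulo $\gcd(t,Q)=p^jQ_0$. Adding $p^{-s}$ to $y/Q$ changes $y$ by $p^{m-s}Q_0$, which is a multiple of $p^jQ_0$. Now \eqref{Eigen} gives $(\kappa-1)\Psi(y/Q)=0$, proving $(*)$.

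Call a positive integer $m$ \emph{null} if $\Psi(y/p^m)=0$ for all $y$ prime to $p$.

\medskip
\emph{Step 1. There are arbitrarily long intervals of null integers.}
Choose a positive multiple $t_0$ of $M_0$ with $t_0w_0\equiv1\pmod{p^s}$. After passing to an infinite subset of $\mathcal N$, we may assume that the powers $p^n$, $n\in\mathcal N$, are all congruent modulo $t_0$. Let $n\in\mathcal N$, and choose $d\geq s$ with $n+d\in\mathcal N$. Then $t_0\mid p^d-1$. For
$$e\leq j\leq (n-s)/2,$$
put $m=n-j$, $Q=p^m$ and $t=p^jt_0$. For every $y$ prime to $p$, the number $w=(1+ty-p^d)/t_0$ is an integer, and
$$w'\equiv w\equiv t_0^{-1}\equiv w_0\pmod{p^s}.$$
By \eqref{Hypothesis} the right side of \eqref{FourTerm} vanishes, and by $(*)$ the integer $n-j$ is null. Since $n$ may be arbitrarily large, the claim follows.

\medskip
\emph{Step 2. There is an $m\geq e$ such that $\Psi(x)=0$ for every rational $x$ whose denominator is exactly divisible by $p^m$.}
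Fix a null integer $n\geq 2e+s$, and put $j=e$ and $m=n-e$. Let $Q=p^mQ_0$ with $Q_0$ any positive integer prime to $p$. Choose $r\geq1$ such that $t_0=p^r-1$ is divisible by $M_0Q_0$, and put $t=p^et_0$. Let $y$ be prime to $Q$. If $d=ri$ with $i\geq1$ and $i\equiv p^ey\pmod{Q_0}$, then
$$p^d=(1+t_0)^i\equiv1+it_0\equiv1+ty\pmod{t_0Q_0}.$$
So Lemma \ref{Exchange} applies for all $d$ in an infinite arithmetic progression. By Step 1, we may choose such a $d$ with $n+d$ null. The integers $w$ and $w'$ are prime to $p$, so the right side of \eqref{FourTerm} vanishes. The claim follows from $(*)$.

\medskip
\emph{Step 3.}
Let $\gamma\in\Gamma_1(M)$ have bottom row $(Mb,\delta)$. The matrix $u=\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)$ fixes $0$, so $\gamma u^i$ has the same period as $\gamma$ for every $i$. The lower left entry of $\gamma u^i$ is $M(b+i\delta)$. As $p\nmid\delta$ and $m\geq e$, we can choose $i$ so that this entry is exactly divisible by $p^m$. Then $\Psi(\gamma u^i\infty)=0$ by Step 2.
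\end{proof}

\section{Twisted sums in the $\Z_2$- and $\Z_3$-extensions}
Now let $p=2$ or $p=3$. For $n\geq2$, let $U_n\subset(\Z/p^n)^\times$ consist of the classes congruent to $1$ modulo $4$ if $p=2$, and to $1$ modulo $3$ if $p=3$. It is a cyclic $p$-group, and
\begin{equation}\label{PlusMinus}
(\Z/p^n)^\times=\{\pm1\}\times U_n.
\end{equation}
If $\chi\in\mathcal X$ has conductor $p^n$, then $\chi$ is injective on $U_n$. So is its reduction $\tilde\chi$, because $\ell\neq p$.

\begin{proposition}\label{Twisted}
Let $p\in\{2,3\}$ divide $N$, and let $\Phi$ be a symbol of level $N$ with values in a finite subfield $\F$ of $\Fbar$. Suppose that $\Phi$ has a nonzero period, and that
\begin{equation}\label{EvenDepleted}
\Phi(-x)=\Phi(x),\qquad \sum_{i\bmod p}\Phi(x+i/p)=0\qquad(x\in\Q).
\end{equation}
Then for all but finitely many $\chi\in\mathcal X$, with $p^n$ the conductor of $\chi$,
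$$\sum_{a\in U_n}\tilde\chi(a)\,\Phi(a/p^n)\neq0.$$
\end{proposition}

\begin{proof}
We begin by taking traces, as in \cite{Washington78}. Enlarge $\F$ so that it contains the fourth roots of unity if $p=2$, and the cube roots of unity if $p=3$. Let $p^s$ be the exact power of $p$ dividing $|\F|-1$. A root of unity of order $p^{s+i}$ has minimal polynomial of the form $X^{p^i}-b$ over $\F$. Thus the field $\F(\tilde\chi)$ generated by the values of $\tilde\chi$ has $p$-power degree over $\F$, and those values that lie outside $\F$ have trace zero.

For $\zeta\in\F$ with $\zeta^{p^s}=1$, put
$$\Phi_\zeta(x)=\sum_{i\bmod p^s}\zeta^i\,\Phi(x+i/p^s).$$
Conjugation by $\left(\begin{smallmatrix}1&i/p^s\\0&1\end{smallmatrix}\right)$ carries $\Gamma_1(Np^{2s})$ into $\Gamma_1(N)$, so $\Phi_\zeta$ is a symbol of level $M=Np^{2s}$. Moreover
\begin{equation}\label{Properties}
\Phi_\zeta(x+p^{-s})=\zeta^{-1}\Phi_\zeta(x),\qquad \Phi_\zeta(-x)=\Phi_{\zeta^{-1}}(x),\qquad \sum_\zeta\Phi_\zeta=p^s\Phi.
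\end{equation}
By \eqref{EvenDepleted}, we have $\Phi_\zeta=0$ unless $\zeta$ has order exactly $p^s$.

Suppose that the sum in the proposition vanishes for a character $\chi$ of conductor $p^n$, where $n\geq2s$. The subgroup of order $p^s$ in $U_n$ consists of the classes $1+ip^{n-s}$, and
$$\tilde\chi(1+ip^{n-s})=\theta^i$$
for some $\theta$ of order $p^s$. Let $w\in U_n$. Multiply the sum by $\tilde\chi(w)^{-1}$ and take the trace from $\F(\tilde\chi)$ to $\F$. Only the terms with $a=w(1+ip^{n-s})$ survive, and we obtain
$$\sum_{i\bmod p^s}\theta^i\,\Phi\Big(\frac w{p^n}+\frac{iw}{p^s}\Big)=0.$$
In other words,
\begin{equation}\label{Vanish}
\Phi_\zeta(w/p^n)=0\qquad\text{whenever }\zeta^w=\theta.
\end{equation}
By \eqref{PlusMinus} and the second identity in \eqref{Properties}, this holds for all $w$ prime to $p$.

If the sum vanishes for infinitely many $\chi$, then \eqref{Vanish} holds for infinitely many $n$ with the same $\theta$. For each $\zeta$ of order $p^s$, the condition $\zeta^w=\theta$ defines one unit class modulo $p^s$. Proposition \ref{Rigidity} shows that all periods of $\Phi_\zeta$ vanish. Summing over $\zeta$, we see that the period homomorphism $\Gamma_1(N)\to\F$ of $\Phi$ vanishes on $\Gamma_1(M)$. Since $p\mid N$, this subgroup has index $p^{4s}$. The image of the homomorphism is an $\ell$-group, so it is trivial. This contradicts our hypothesis.
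\end{proof}

\section{Periods of abelian varieties with complex multiplication}
The prime $p$ plays no part in this section. Let $k\subset\overline\Q$ be an imaginary quadratic field of discriminant $D$, with absolute Galois group $G_k$, and let $c$ be complex conjugation.

\begin{definition}
For a continuous character $\xi\colon G_k\to\Fbar^\times$, put $\xi^c(\sigma)=\xi(c\sigma c)$. We call $\xi$ \emph{symmetric} if $\xi^c=\xi$, and \emph{asymmetric} otherwise.
\end{definition}

The character $\xi$ is symmetric exactly when the extension $k_\xi$ of $k$ that it cuts out is abelian over $\Q$. Indeed, if $\xi^c=\xi$, then $k_\xi/\Q$ is Galois and $\Gal(k_\xi/k)$ is a central subgroup of index $2$. The converse is clear.

By a \emph{Hecke character} we always mean a primitive one of type $(1,0)$. This is a homomorphism $\varphi$ from the group of fractional ideals of $k$ prime to its conductor $\ff$ into $\overline\Q^\times$, with $\varphi((\alpha))=\alpha$ for $\alpha\equiv1\pmod\ff$. Its values generate a CM field $L$ containing $k$, and $\varphi(\fa)\bar\varphi(\fa)=\Nm\fa$. Let $\lambda$ be the prime of $L$ determined by $\cO$. By class field theory there is a character $\tilde\varphi\colon G_k\to\Fbar^\times$ that sends the arithmetic Frobenius at a prime $\fr\nmid\ell\ff$ to the reduction of $\varphi(\fr)$.

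By Casselman's theorem \cite[Theorem 6]{ShimuraZeta}, there is an abelian variety $A=A_\varphi$ over $k$, of dimension $[L:\Q]/2$ and with multiplication by $L$, whose Frobenius endomorphism at each prime $\fr\nmid\ff$ is $\varphi(\fr)$. After an isogeny we may assume that $O_L$ acts on $A$. Then $\End_k(A)=O_L$, since the Frobenius elements generate $L$. The variety $A$ has good reduction outside $\ff$, and $G_k$ acts on $A[\lambda]$ through $\tilde\varphi$. The CM type consists of the embeddings of $L$ that fix $k$, so $\Lie(A)$ is a line over $L$ on which $k\subset L$ acts by scalars.

Let $\mathcal A$ be the N\'eron model of $A$ over $O_k$. Both
$$\Lie(\mathcal A)\qquad\text{and}\qquad H=H_1(A(\C),\Z)$$
are invertible $O_L$-submodules of $\Lie(A)\otimes_k\C$. This space is free of rank one over $L\otimes_k\C=L\otimes_\Q\mathbb R$, and any nonzero element of $H\otimes\Q$ is a basis. Let $\mathbf L\in L\otimes_k\C$ be the value at $s=1$ of the continuation of $\sum_\fa\bar\varphi(\fa)\otimes\Nm\fa^{-s}$. Write $|\cdot|$ for the order ideal of a finite $O_L$-module. We use the following result \cite[Theorem 1.2]{BF}.

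\begin{theorem}[Burungale, Flach]\label{BSD}
Suppose that $\mathbf L$ is invertible. Then $A(k)$ and $\Sha(A/k)$ are finite, and
$$\mathbf L\cdot\Lie(\mathcal A)=\frac{|\Sha(A/k)|\,\prod_v|C_v|}{|A(k)|\,|A^t(k)|}\cdot H.$$
Here $C_v$ is the group of components of $\mathcal A$ at the prime $v$, and $O_L$ acts on the dual variety $A^t$ by functoriality.
\end{theorem}

The series
$$f=f_\varphi=\sum_{(\fa,\ff)=1}\bar\varphi(\fa)\,q^{\Nm\fa}=\sum_{n\geq1}a_nq^n,\qquad q=e^{2\pi iz},$$
taken over integral ideals, is a newform of weight $2$ on $\Gamma_1(N)$, where $N=|D|\Nm\ff$ (see \cite[\S3]{Ribet}). Put
$$[x]=[x]_\varphi=2\pi i\int_{i\infty}^x f(z)\,dz.$$
This is a complex-valued symbol of level $N$, and $[0]=L(f,1)$. If we regard the $a_n$ as elements of $L$, the same integral defines an element $\langle x\rangle$ of $L\otimes_k\C$. Its component at the inclusion $L\subset\C$ is $[x]$, and $\langle0\rangle=\mathbf L$.

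Let $X$ be the model of $X_1(N)$ over $\Q$ that classifies elliptic curves with an embedding of $\mu_N$. We recall its standard properties from \cite[\S\S9, 10, 12]{DiamondIm}. The cusp $\infty$ is rational, and complex conjugation acts on $X(\C)$ by $z\mapsto-\bar z$. The curve has a smooth model over $\Z$, not proper at the primes dividing $N$, on which $\infty$ is a section with formal parameter $q$. Embed $X$ in its Jacobian $J$ by sending $\infty$ to $0$, and let the Hecke operators act on $J$ so that they induce the usual operators on differentials.

\begin{lemma}\label{Parametrization}
There are a $k$-homomorphism $\pi\colon J\to A$ and a nonzero element $v\in\Lie(\mathcal A)$ with the following properties.
\begin{enumerate}
\item For $\gamma\in\Gamma_1(N)$, the map $\pi_*$ sends the class of the path from $\infty$ to $\gamma\infty$ to $\langle\gamma\infty\rangle v\in H$.
\item The image of $H_1(X(\C),\Z)$ under $\pi_*$ is not contained in $\lambda H$.
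\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the $O_L$-module of all $\pi\in\Hom_k(J,A)$ with $\pi T_n=a_n\pi$ for every $n$. That $P\neq0$ is essentially a theorem of Shimura \cite{ShimuraFactors}. We check it with our normalizations. Let $\epsilon$ be the character of $f$, and let $V_f$ be the two-dimensional quotient of $V_\ell J\otimes_{\Q_\ell} L_\lambda$ on which each $T_n$ acts by $a_n$. For the model $X$, the Eichler--Shimura relation says that the arithmetic Frobenius at a prime $r\nmid N\ell$ has characteristic polynomial
$$Y^2-\epsilon(r)^{-1}a_rY+\epsilon(r)^{-1}r$$
on $V_f$. If $r=\fr\bar\fr$ splits in $k$, then $a_r=\bar\varphi(\fr)+\bar\varphi(\bar\fr)$ and $\epsilon(r)r=\bar\varphi(\fr)\bar\varphi(\bar\fr)$, so the roots are $\varphi(\fr)$ and $\varphi(\bar\fr)$. By Chebotarev's theorem and semisimplicity, $V_\lambda A$ is a quotient of $V_f$ as a $G_k$-module. By Faltings' theorem \cite{Faltings}, the linear equations defining $P$ have a nonzero solution in $\Hom_k(J,A)\otimes\Q_\ell$. Hence $P\neq0$.

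Choose $\pi\in P$ outside $\lambda P$. If the image of $\pi_*$ lay in $\lambda H$, then $b\pi$ would be a homomorphism, and hence an element of $P$, for every $b\in\lambda^{-1}$. This would put $\pi$ in $\lambda P$. So (2) holds.

Pull back to $X$ the canonical invariant differential of $A$ with values in $\Lie(A)$. The result is a cusp form with coefficients in $\Lie(A)$ on which $T_n$ acts by $a_n$. It therefore equals
$$\Big(\sum_{n\geq1} a_nq^n\Big)v\,\frac{dq}q,$$
where $v\neq0$ is the image of the tangent vector $\partial/\partial q$ at $\infty$. Integration gives (1). Finally, the smooth model of $X$ stays smooth over $O_k$. By the N\'eron mapping property, $X_k\to A$ extends to a morphism from that model to $\mathcal A$. Hence $v\in\Lie(\mathcal A)$.
\end{proof}

The map $\Lie(A)\otimes_k\C\to\C$ that sends $zv$ to the component of $z$ at the inclusion $L\subset\C$ is $L$-linear, and it is injective on $H\otimes\Q$. Choose a generator of the localization $H_{(\lambda)}$, and let $\Omega=\Omega_\varphi\in\C^\times$ be its image.

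\begin{proposition}\label{Periods}
Suppose that $\tilde\varphi$ is asymmetric.
\begin{enumerate}
\item For all $x\in\Q$ we have $\langle x\rangle v\in H_{(\lambda)}$, and so $[x]/\Omega\in\cO\cap L$.
\item There is a $\gamma\in\Gamma_1(N)$ for which $\big([\gamma\infty]+[-\gamma\infty]\big)/\Omega$ is a unit of $\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) we use Manin's argument \cite{Manin}. The field $\Q(\mu_{N\ell})$ contains $k$, but it does not contain the field cut out by $\tilde\varphi$. By Chebotarev's theorem there is a prime $r\equiv1\pmod{N\ell}$, with a factor $\fr$ in $k$, such that $\varphi(\fr)\not\equiv1\pmod\lambda$. As $\varphi((r))=r$, we have
$$1+r-a_r=\big(1-\varphi(\fr)\big)\big(1-r/\varphi(\fr)\big),$$
which is a unit at $\lambda$. The formula for $T_r$ gives
$$(a_r-1-r)\langle x\rangle=\big(\langle rx\rangle-\langle x\rangle\big)+\sum_{i\bmod r}\Big(\Big\langle\frac{x+i}r\Big\rangle-\langle x\rangle\Big).$$
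Since $r\equiv1\pmod N$, the cusps $rx$ and $(x+i)/r$ are $\Gamma_1(N)$-equivalent to $x$. Each difference on the right is thus of the form $\langle\gamma\infty\rangle$, and (1) follows from Lemma \ref{Parametrization}.

For (2), identify $H_1(X(\C),\Z)/\ell$ with $J[\ell]$, and $H/\lambda H$ with $T_\ell A/\lambda$. Then $\pi$ induces a map $\rho\colon J[\ell]\to H/\lambda H$, which is nonzero by Lemma \ref{Parametrization}. For $\sigma\in G_k$ we have
$$\rho\circ\sigma=\tilde\varphi(\sigma)\,\rho,\qquad (\rho\circ c)\circ\sigma=\tilde\varphi^c(\sigma)\,(\rho\circ c).$$
The two characters differ, so $\rho+\rho\circ c\neq0$. Now $c$ carries the path from $\infty$ to $\gamma\infty$ to the path from $\infty$ to $-\gamma\infty$, and every class in $H_1(X(\C),\Z)$ is represented by such a path. This proves (2).
\end{proof}

Part (2) involves no division by $2$ or by $\sqrt D$. This is why the primes $\ell$ dividing $2D$ need no separate treatment.

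\begin{proposition}\label{Criterion}
Suppose that $\tilde\varphi$ is asymmetric, that $[0]\neq0$, and that $[x]/[0]\in\cO$ for all $x\in\Q$. Then $A(k)$ is finite and $\Sha(A/k)[\lambda]=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{Periods}, all the numbers $[x]/\Omega$ lie in $\cO$ and one of them is a unit. The hypothesis forces $[0]/\Omega$ to be a unit. Thus $\mathbf Lv$ generates $H_{(\lambda)}$. In particular $\mathbf L$ is invertible, and Theorem \ref{BSD} applies. Since $v\in\Lie(\mathcal A)$, the fractional ideal in that theorem has valuation at most $0$ at $\lambda$.

The group $G_k$ acts on $A[\lambda]$ by $\tilde\varphi$ and on $A^t[\lambda]$ by $\omega\tilde\varphi^{-1}$, where $\omega$ is the cyclotomic character modulo $\ell$. Both characters are asymmetric, and hence nontrivial. So the denominator $|A(k)|\,|A^t(k)|$ is prime to $\lambda$. The numerator is a product of integral ideals, and each of them must then be prime to $\lambda$.
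\end{proof}

\section{Selmer groups of the cyclotomic twists}
For a Hecke character $\varphi$ and $\chi\in\mathcal X$, let $\varphi\chi$ be the primitive Hecke character attached to $\fa\mapsto\varphi(\fa)\chi(\Nm\fa)$. Its reduction is $\tilde\varphi\tilde\chi$, where we view $\tilde\chi$ as a character of $G_k$. Since $\tilde\chi$ is symmetric, $\tilde\varphi\tilde\chi$ is asymmetric whenever $\tilde\varphi$ is.

\begin{theorem}\label{ShaTheorem}
Let $p\in\{2,3\}$, and let $\varphi$ be a Hecke character of $k$ with $\tilde\varphi$ asymmetric. For all but finitely many $\chi\in\mathcal X$, the group $A_{\varphi\chi}(k)$ is finite and $\Sha(A_{\varphi\chi}/k)[\lambda]=0$. Here $\lambda$ is the prime determined by $\cO$ in the field of values of $\varphi\chi$.
\end{theorem}

\begin{proof}
For all but finitely many $\chi$, the conductor of $\varphi\chi$ is divisible by every prime of $k$ above $p$. We consider only such $\chi$. Replacing $\varphi$ by one of its twists, we may assume that $\varphi$ itself has this property. Then $p\mid N$ and $a_m=0$ for $p\mid m$, so that $\sum_{i\bmod p}f(z+i/p)=0$.

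Let $\Phi(x)$ be the reduction of $([x]_\varphi+[-x]_\varphi)/\Omega_\varphi$. This is a symbol of level $N$, because $x\mapsto-x$ normalizes $\Gamma_1(N)$, and it satisfies \eqref{EvenDepleted}. By Proposition \ref{Periods}, it takes values in a finite field and has a nonzero period.

Let $\chi$ have conductor $p^n$, $n\geq2$, and Gauss sum $\tau(\chi)$. We have
$$\tau(\chi)f_{\varphi\chi}(z)=\tau(\chi)\sum_{m\geq1}\bar\chi(m)a_mq^m=\sum_{a\bmod p^n}\chi(a)f(z+a/p^n).$$
Integrating, we find
\begin{equation}\label{Birch}
\frac{\tau(\chi)\,[x]_{\varphi\chi}}{\Omega_\varphi}=\sum_{a\bmod p^n}\chi(a)\,\frac{[x+a/p^n]_\varphi}{\Omega_\varphi}.
\end{equation}
The right side lies in $\cO$ for every $x$. For $x=0$ its reduction is $\sum_{a\in U_n}\tilde\chi(a)\Phi(a/p^n)$, by \eqref{PlusMinus} and because $\chi$ is even. By Proposition \ref{Twisted}, this is nonzero for all but finitely many $\chi$. For those $\chi$, equation \eqref{Birch} shows that $[0]_{\varphi\chi}\neq0$ and that $[x]_{\varphi\chi}/[0]_{\varphi\chi}\in\cO$ for all $x$. Now apply Proposition \ref{Criterion} to $\varphi\chi$.
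\end{proof}

\begin{definition}
Let $S$ be a finite set of primes of $k$ containing those above $p\ell$, and let $k_S$ be the maximal extension of $k$ unramified outside $S$. Let $V$ be a finite-dimensional continuous representation of $\Gal(k_S/k)$ over $\Fbar$. With $k_n=k\B_{p,n}$, put
$$R_n(V)=\ker\Big(H^1(k_S/k_n,V)\longrightarrow\bigoplus_{w}H^1(k_{n,w},V)\Big),$$
where $w$ runs over the primes of $k_n$ above $S$.
\end{definition}

\begin{corollary}\label{Fine}
In the situation of Theorem \ref{ShaTheorem}, suppose that $S$ contains the primes dividing the conductor of $\varphi$. Then $R_0(\tilde\varphi\tilde\chi)=0$ for all but finitely many $\chi\in\mathcal X$.
\end{corollary}

\begin{proof}
Let $A=A_{\varphi\chi}$ satisfy the conclusion of Theorem \ref{ShaTheorem}. The representation $\tilde\varphi\tilde\chi$ is obtained from $A[\lambda]$ by extension of scalars, so we may work with $A[\lambda]$. In the sequence
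$$H^1(k_S/k,A[\lambda])\longrightarrow H^1(k,A[\lambda^\infty])\longrightarrow H^1(k,A),$$
the first map is injective because $A(k)[\lambda]=0$, and the second because $A(k)$ is finite. Consider a class in the first group that is trivial at each prime of $S$. At a prime outside $S$ it is unramified and $A$ has good reduction, so its image in the local cohomology of $A$ vanishes by Lang's theorem. The infinite place of $k$ is complex. The class therefore maps into $\Sha(A/k)[\lambda]$, which is zero.
\end{proof}

\section{Class groups of the layers}
Call a representation $V$ \emph{bounded} if $\dim R_n(V)$ is bounded independently of $n$. Each $R_n(V)$ is finite-dimensional. We will use repeatedly that every finite prime splits into only finitely many primes in a cyclotomic $\Z_p$-extension.

\begin{lemma}\label{Devissage}
Let $0\to V'\to V\to V''\to0$ be exact. If $V'$ and $V''$ are bounded, then so is $V$.
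\end{lemma}

\begin{proof}
Let $g$ be a bound for the number of primes of $k_n$ above $S$. A class in the kernel of $R_n(V)\to R_n(V'')$ comes from a class in $H^1(k_S/k_n,V')$ whose localization at each $w$ above $S$ lies in the image of $H^0(k_{n,w},V'')$. The classes with this property form a space of dimension at most $\dim R_n(V')+g\dim V''$. Hence
$$\dim R_n(V)\leq\dim R_n(V')+\dim R_n(V'')+g\dim V''.$$
The lemma follows.
\end{proof}

The next theorem contains the Main Theorem, which is the case of trivial commutator subgroup.

\begin{theorem}\label{Final}
Let $p\in\{2,3\}$ and $\ell\neq p$. Let $E$ be a finite Galois extension of an imaginary quadratic field $k$, and suppose that the commutator subgroup of $\Gal(E/k)$ is an $\ell$-group. Then for every subfield $K$ of $E$, the $\ell$-part of $\Cl(K_n)$ is independent of $n$ for all large $n$.
\end{theorem}

\begin{proof}
Let $V=\Fbar[\Gal(E/k)]$. A normal $\ell$-subgroup acts trivially on every simple module in characteristic $\ell$, so the composition factors of $V$ are characters $\xi$.

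Each $\xi$ is the reduction of a Hecke character $\varphi_\xi$. To construct one, take any Hecke character $\varphi_0$ and multiply it by the Teichm\"uller lift of $\xi\tilde\varphi_0^{-1}$. Let $S$ consist of the primes of $k$ that divide $p\ell$, ramify in $E$, or divide the conductor of some $\varphi_\xi$. We claim that every $\xi$ is bounded.

Suppose first that $\xi$ is symmetric. Then $k_\xi$ is abelian over $\Q$, and $[k_\xi:k]$ is prime to $\ell$. Restriction to $k_\xi\B_{p,n}$ is therefore injective on $R_n(\xi)$, and it takes values in the everywhere unramified homomorphisms. Thus
$$R_n(\xi)\hookrightarrow\Hom\big(\Cl(k_\xi\B_{p,n}),\Fbar\big),$$
and $\xi$ is bounded by Theorem \ref{Washington}.

Suppose next that $\xi$ is asymmetric. The group $\Gal(k_n/k)=\Gal(\B_{p,n}/\Q)$ has order prime to $\ell$, so Shapiro's lemma gives
$$R_n(\xi)\cong\bigoplus_\chi R_0(\xi\tilde\chi),$$
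where $\chi$ runs over the characters of this group. By Corollary \ref{Fine}, only finitely many $\chi\in\mathcal X$ contribute. This proves the claim.

By Lemma \ref{Devissage}, $V$ is bounded. Its restriction to $k_n$ is a sum of copies of $\Fbar[\Gal(E_n/k_n)]$, where $E_n=E\B_{p,n}$. By Shapiro's lemma again, $R_n(V)$ contains $\Hom(\Cl_S(E_n),\Fbar)$, where $\Cl_S(E_n)$ is the quotient of $\Cl(E_n)$ by the classes of the primes above $S$. The number of these primes is bounded. Hence the $\ell$-rank of $\Cl(E_n)$ is bounded. By class field theory, the cokernel of the norm $\Cl(E_n)\to\Cl(K_n)$ has order at most $[E:K]$, so the $\ell$-rank of $\Cl(K_n)$ is bounded too.

Finally, extension of ideals from $K_n$ to $K_{n+1}$, followed by the norm, is multiplication by a power of $p$. So the $\ell$-part of $\Cl(K_n)$ is a direct summand of the $\ell$-part of $\Cl(K_{n+1})$. The ranks are nondecreasing and bounded, and once they are constant the complementary summand is trivial.
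\end{proof}

For example, the Galois closure of a quartic field with group $S_4$ has group $A_4$ over the quadratic field generated by the square root of the discriminant. The commutator subgroup of $A_4$ has order $4$. So if the discriminant is negative, the $2$-part of the class number is bounded in the cyclotomic $\Z_3$-extension of the quartic field.

\section{Summary and open cases}
For $p\in\{2,3\}$ and $K$ as in the Main Theorem, each prime $\ell\neq p$ divides the ratio $h(K_{n+1})/h(K_n)$ for only finitely many $n$. Table \ref{Summary} compares this with Washington's theorem.

\begin{table}[ht]
\caption{Cases of Conjecture \ref{General} proved for all $\ell\neq p$}\label{Summary}
\begin{tabular}{@{} l l l @{}}
\hline
\textbf{Base field $K$ contained in} & \textbf{Prime $p$} & \\
\hline
an abelian extension of $\Q$ & all & Washington (1978)\\
an abelian extension of $\Q(\sqrt{-d})$, $d>0$ & $2$, $3$ & Main Theorem\\
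\hline
\end{tabular}
\end{table}

We have not proved the Main Theorem for $p\geq5$. The restriction enters only through \eqref{PlusMinus}. For larger $p$, the trace in Section 3 leaves a sum of symbols at the points $\eta w/p^n$, with $\eta$ running over the $(p-1)$st roots of unity in $\Z_p$, and Lemma \ref{Exchange} does not separate these terms. A conjecture on their joint distribution is made in \cite{Cusp}. Any proof that the right side of \eqref{Birch} at $x=0$ is a unit for almost all $\chi$ would extend the Main Theorem to that $p$, with no other change.

Our proof does not say at which layer the $\ell$-part becomes constant, since Proposition \ref{Rigidity} draws its conclusion by comparing exceptional layers with one another. Also, a totally real field that satisfies the hypothesis of the Main Theorem is already abelian over $\Q$, so totally real cubic fields with group $S_3$ are not covered. Lastly, as with Theorem \ref{Washington}, the primes $\ell$ are treated one at a time. Weber's problem and Miller's conjecture, which concern all $\ell$ at once, remain open.

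\end{document}
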